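# Dimension-free Riesz transforms of all orders on nilpotent Lie groups, and Grušin operators with rough coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Riesz transforms of order $k$ of any sub-Laplacian on any nilpotent Lie group are bounded on $L^p$, $1<p<\infty$, by a constant depending only on $p$, $k$ and the step of the group. The reverse inequality holds with the same uniformity. This extends Stein's dimension-free theorem from $\mathbb R^n$ to all nilpotent groups. For $p>2$ it is new already for $k=1$ and step two. The dependence on the step can be dropped only in the known case $k=1$, $p\le2$. The same method gives dimension-free bounds for the Grušin operators $-\Delta_x-c(x)\Delta_y$ when $c$ is merely measurable and comparable to $|x|^\delta$, $\delta>0$.

## 1. Introduction

An *isometric representation* of a Lie group $G$ on a σ-finite measure space $M$ is a consistent family $U$ of strongly continuous representations by isometries of the complex spaces $L^q(M)$, $1\le q<\infty$. Let $\mathcal D$ be the space of functions that are smooth vectors in all these spaces. The main example is right translation on $M=G$. There the generators are the left-invariant vector fields, and $C_c^\infty(G)\subset\mathcal D$.

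For any elements $e_1,\dots,e_n$ of the Lie algebra, put
$$X_i=dU(e_i),\qquad L=-\sum_{i=1}^nX_i^2,\qquad |\nabla^kf|=\Big(\sum_{i_1,\dots,i_k=1}^n|X_{i_1}\cdots X_{i_k}f|^2\Big)^{1/2}.$$
We write $\|\nabla^kf\|_p$ for the $L^p$ norm of $|\nabla^kf|$.

**Theorem A.** *Let $1<p<\infty$ and let $k,s\ge1$ be integers. There is a constant $C=C(p,k,s)$ such that*
$$C^{-1}\|L^{k/2}f\|_p\le\|\nabla^kf\|_p\le C\|L^{k/2}f\|_p\qquad(f\in\mathcal D)\tag{1}$$
*for every connected nilpotent Lie group of step at most $s$, every isometric representation, every $n$, and all $e_1,\dots,e_n$.*

### Previous results

With a constant depending on the group and the vector fields, (1) is due to Folland [F] for stratified groups and to ter Elst, Robinson and Sikora [ERS] for nilpotent groups. Robinson and Sikora [RS] transferred it to isometric representations in order to treat Grušin operators.

Dimension-free bounds for all $p$ were known for special groups:

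- On $\mathbb R^n$ they are due to Stein [St]; see also [DR, P].
- On Heisenberg groups the case $k=1$ is due to Coulhon, Müller and Zienkiewicz [CMZ]. Sanjay and Thangavelu [ST1] treated certain transforms of higher order.
- On groups of Heisenberg type, Lust-Piquard [LP] proved the case $k=1$ with a constant depending on the dimension of the centre. Barbas [B] improved the bound.

The best general result is that of Mao, Wang and Zhang [MWZ], who build on the obstacle method of Ouyang, Spector and Stockdale [OSS]. For $k=1$ they prove weak type $(1,1)$ and $L^p$ bounds, $1<p\le2$, uniformly over all stratified groups. For each $p>2$ they show that the norms diverge along a sequence of groups whose steps tend to infinity. They suggest that a uniform bound for $p>2$ might survive under a restriction on the structure or on the step [MWZ, Remark 1.5].

### What is new

Theorem A shows that a bound on the step suffices, for every $p$ and every order. This is the right dependence. The constant in the upper bound of (1) must depend on $s$ when $k=1$ and $p>2$, by [MWZ]. In Section 6 we show that it must also depend on $s$ when $k\ge2$, for every $p$. We also obtain an endpoint estimate.

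**Corollary B.** *On every stratified group of step at most $s$, the operator $\nabla^2L^{-1}$ is of weak type $(1,1)$ with a constant depending only on $s$.*

Theorem A applies directly to the following operators, with constants independent of all dimensions.

- The Grušin operator $-\Delta_x-|x|^{2N}\Delta_y$, with the fields $\partial_{x_j}$ and $x_{\nu_1}\cdots x_{\nu_N}\partial_{y_l}$. Here $s=N+1$. This makes the main $L^p$ theorem of [RS] dimension-free. The first-order case with $N=1$ and $y\in\mathbb R$ is in [ST2].
- The magnetic Schrödinger operators $-\sum_j(\partial_j+iA_j)^2+\sum_lQ_l^2$, where $A_j,Q_l$ are real polynomials of degree at most $d$. Here $s=d+1$.

Robinson and Sikora end [RS] with two questions about $-\Delta_x-c(x)\Delta_y$. What happens for $c(x)=|x|^\delta$ when $\delta$ is not an even integer? What happens if $c$ is only comparable to $|x|^{2N}$? No nilpotent group is available in these cases, but our method answers both questions for the first-order transforms.

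**Theorem C.** *Let $Q:\mathbb R^n\to\mathbb R^l$ be a polynomial map of degree at most $d$, where $d\ge1$. Let $\delta>0$, and let $c$ be measurable with*
$$|Q|^\delta\le c\le\kappa|Q|^\delta.\tag{2}$$
*Define $H=-\Delta_x-c(x)\Delta_y$ on $\mathbb R^{n+m}$ as a form sum. Then for $1<p<\infty$ and $f\in L^2\cap L^p$,*
$$\|\nabla_xH^{-1/2}f\|_p+\|c^{1/2}\nabla_yH^{-1/2}f\|_p\le C(p,d,\delta,\kappa)\|f\|_p.$$
*The same bound holds for $(\nabla,c^{1/2})(-\Delta+c)^{-1/2}$ on $\mathbb R^n$.*

This covers every $c$ comparable to $|x|^\delta$ and every nonnegative polynomial. For Grušin operators with rough coefficients, boundedness was known for $p\le2$ [RS0]. He [H] treats $p>2$ for a related family with exact power coefficients and dimension-dependent constants. For Schrödinger operators, dimension-dependent bounds go back to Shen [Sh]. Dimension-free bounds were known for $p\le2$ [D] and, for all $p$, for special potentials [UZ].

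### Method

Pointwise gradient bounds for the heat semigroup are not dimension-free here. The best constant in the reverse Poincaré inequality is already unbounded over the free groups of step two [BB].

Instead we use Gaussian combinations of the $X_i$, an idea of Pisier [P]. Any $k$ such combinations generate a representation of one fixed nilpotent group, to which [RS] applies. The task is then to compare the sub-Laplacian of that representation with $L$. Interpolation reduces this to an $L^2$ Bernstein inequality of arbitrarily high order (Section 3).

We prove that inequality in Section 4. The key step is a decoupling estimate for products of noncommuting Gaussian brackets. It feeds a bootstrap modelled on Kohn's proof of Hörmander's theorem.

## 2. Standard tools

Call a nonnegative self-adjoint operator $S$ on $L^2(M)$ a *contraction generator* if $e^{-tS}$ is a contraction on every $L^q(M)$, $1\le q\le\infty$. Scalar operators act componentwise on $\mathbb C^n$-valued functions, and $\mathbb C^n$ has the Euclidean norm. Norms without a subscript are $L^2$ norms.

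Fix $s$. Let $\mathbb F_n$ be the simply connected free nilpotent group of step $s$ on $n$ generators. By composing $U$ with the natural homomorphism $\mathbb F_n\to G$, we assume that $G=\mathbb F_n$ and that the $e_i$ are its generators.

**(T1) Heat semigroup** [F, FS]. We have $e^{-tL}=\int h_t(x)U(x)\,dx$, where $h_t$ is a symmetric probability density in the Schwartz class. So $L$ is a contraction generator, and $e^{-tL}$ maps $L^2$ continuously into its space of smooth vectors. The space $\mathcal D$ is dense in each $L^p$. It is invariant under $X_i$, $e^{-tL}$ and $(\eta+L)^{-\alpha}$ for $\eta,\alpha>0$. For $f\in\mathcal D$, $(\eta+L)^\alpha f\to L^\alpha f$ in $L^p$ as $\eta\to0$.

**(T2) Estimates for a fixed group** [RS, Theorem 2.3]. For $j\le k$ and smooth vectors $u\in L^p$,
$$\|X_{i_1}\cdots X_{i_j}u\|_p\le C(n,s,k,p)\|(1+L)^{k/2}u\|_p.$$
The constant does not depend on the representation. This is Folland's theorem combined with Coifman–Weiss transference. We use it only for groups with $s$ or $k$ generators.

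**(T3) Smooth vectors** ([N]; [RS, Corollary 2.4]). If $b_1,\dots,b_l$ generate the Lie algebra, then $1-\sum dU(b_j)^2$ is essentially self-adjoint on the space of smooth vectors in $L^2$. That space is the intersection of the domains of the powers of the closure. Hence it is invariant under, and a core for, all real powers.

**(T4) Imaginary powers** [C, CD]. For every contraction generator $S$, $\eta>0$ and $1<q<\infty$,
$$\|(\eta+S)^{it}\|_{q\to q}\le C_qe^{\pi|t|},$$
where $C_q$ depends only on $q$. By the Marcinkiewicz–Zygmund theorem the same holds on $L^q(M;\mathbb C^n)$.

**(T5) Heinz–Kato inequality** [K]. Let $A,B\ge1$ be self-adjoint operators on two Hilbert spaces and let $J$ be bounded. If $\|AJv\|\le C\|Bv\|$ on a core of $B$, then $\|A^\theta Jv\|\le C^\theta\|J\|^{1-\theta}\|B^\theta v\|$ for $0\le\theta\le1$.

**(T6) Gaussian polynomials** [J]. For Hilbert-space-valued polynomials of degree at most $d$ in independent standard Gaussian variables, the $L^q$ and $L^2$ norms are equivalent when $1\le q<\infty$. The constants depend only on $d$ and $q$.

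## 3. From Bernstein inequalities in $L^2$ to estimates in $L^p$

Interpolation with imaginary powers is a familiar tool for Riesz transforms; see, for example, [AB]. Here $L^2$ estimates of high enough order reach every $p$.

**Lemma 1.** *Let $S,T$ be contraction generators on $M_1,M_2$. Let $J:L^q(M_1;\mathbb C^n)\to L^q(M_2)$ be linear, with norm at most $b_q$ for each $1<q<\infty$. Suppose that for all integers $r\ge1$, all $\lambda>0$ and all $v\in\operatorname{ran}\mathbf 1_{[0,\lambda]}(S)$, we have $Jv\in D(T^r)$ and*
$$\|T^rJv\|\le c_r\lambda^r\|v\|.\tag{3}$$
*Then for $\alpha,\eta>0$, $1<p<\infty$ and $v\in L^2\cap L^p$,*
$$\|(\eta+T)^\alpha J(\eta+S)^{-\alpha}v\|_p\le C\|v\|_p,$$
*where $C$ depends only on $\alpha$, $p$, $(b_q)$ and $(c_r)$.*

*Proof.* The hypotheses are unchanged if $S$ and $T$ are both divided by $\eta$, so assume $\eta=1$. Put $A=1+T$, $B=1+S$ and $v_j=\mathbf 1_{[2^j,2^{j+1})}(B)v$ for $j\ge0$. By (3), $\|A^rJv_j\|\le C_r2^{jr}\|v_j\|$ for every integer $r\ge0$. For $r\ge1$ and $i\le j$ it follows that
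$$|\langle A^rJv_i,A^rJv_j\rangle|\le\|A^{r+1}Jv_i\|\,\|A^{r-1}Jv_j\|\le C2^{i-j}\|B^rv_i\|\,\|B^rv_j\|.$$
Summing over $i,j$ shows that $A^rJB^{-r}$ is bounded on $L^2$.

Choose an integer $r$ so large that $\theta=\alpha/r<2\min(1/p,1-1/p)$. Then $1/p=(1-\theta)/q+\theta/2$ for some $1<q<\infty$.

Consider $A^zJB^{-z}$ on the strip $0\le\operatorname{Re}z\le r$. By (T5) this family is uniformly bounded on $L^2$. Its matrix coefficients between vectors of bounded spectral support are entire. By density it is therefore weakly continuous on the strip and analytic inside.

On $\operatorname{Re}z=0$ its $L^q$ norm is at most $b_qC_q^2e^{2\pi|z|}$, by (T4). On $\operatorname{Re}z=r$ its $L^2$ norm is that of $A^rJB^{-r}$. Stein's interpolation theorem at $z=\alpha$ gives the result. ∎

## 4. A dimension-free Bernstein inequality

In this section constants depend only on $s$ and on the integer $r$ under discussion.

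### 4.1 Gaussian brackets

Let $\mathcal H=L^2(M)$, with space of smooth vectors $\mathcal H^\infty$. Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\mathbb R^n$, defined on a probability space $\Omega$. We call their indices *letters*. Put
$$Y_a=\sum_{i=1}^ng_{a,i}X_i.$$
These operators act on the space $\mathcal P\subset L^2(\Omega;\mathcal H)$ of polynomials in the $g_{a,i}$ with coefficients in $\mathcal H^\infty$. We identify $\mathcal H$ with the constants in $L^2(\Omega;\mathcal H)$. All inner products and norms include the expectation $\mathbb E$.

For $m\ge1$ and $\omega\in\Omega$, let $\phi_\omega:\mathbb F_m\to\mathbb F_n$ be the homomorphism whose differential sends the $a$-th generator to $\sum_ig_{a,i}(\omega)e_i$. Then
$$(\pi_m(x)u)(\omega)=U(\phi_\omega(x))\,u(\omega)$$
defines an isometric representation of $\mathbb F_m$ on $\Omega\times M$. By dominated convergence, polynomials whose coefficients are smooth vectors in $L^q(M)$ are smooth vectors of $\pi_m$ in $L^q(\Omega\times M)$. The generators act on them as $Y_1,\dots,Y_m$. Let
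$$T_m=-\sum_{a=1}^mY_a^2$$
be the sub-Laplacian of $\pi_m$. The constant in (T2) for $\pi_m$ does not depend on $n$.

A *bracket* is a formal iterated commutator of the $Y_a$ with between $1$ and $s$ entries. Letters may repeat: examples are $Y_1$ and, if $s\ge3$, $[Y_1,[Y_1,Y_2]]$. We use three properties.

- Brackets are skew-symmetric on $\mathcal P$.
- The commutator of two brackets is a bracket or zero.
- Up to renaming letters, the number of brackets is finite and depends only on $s$.

Let $W$ be the finite set of brackets with letters in $\{1,\dots,s\}$. For $w\in W$ and $j\ge1$, let $w^{(j)}$ be obtained by adding $js$ to each letter of $w$. Define on $\mathcal H^\infty$
$$\Lambda=1-\sum_{w\in W}\mathbb E(w^2).$$
Expanding each $w$ in real orthonormal polynomials shows that $\Lambda=1-\sum dU(b_j)^2$, where the $b_j$ span the Lie algebra. So (T3) applies to $\Lambda$.

### 4.2 Decoupling

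For $F=(F_1,\dots,F_n)\in(\mathcal H^\infty)^n$, write $F(g_a)=\sum_ig_{a,i}F_i$.

**Proposition 2.** *For all brackets $w_1,\dots,w_r$ and every letter $a$,*
$$\|w_1\cdots w_rF(g_a)\|\le C\|\Lambda^{r/2}F\|.\tag{4}$$
*In particular, $\|w_1\cdots w_rv\|\le C\|\Lambda^{r/2}v\|$ for $v\in\mathcal H^\infty$.*

*Proof.* The last assertion follows from (4) by taking $F=(v,0,\dots,0)$ and a letter $a$ that occurs in no $w_j$.

Fix $F$. Call a formal expression $\tau=w_1\cdots w_rF(g_a)$ a *term of order $r$*. Let $N_r$ be the largest norm of a term of order at most $r$. It is finite, since there are finitely many such terms up to renaming letters. Also $N_0=\|F\|$. We prove, for $r\ge1$, that
$$N_r^2\le C\|\Lambda^{r/2}F\|^2+CN_rN_{r-1}.\tag{5}$$
This gives $N_r\le C\|\Lambda^{r/2}F\|+CN_{r-1}$, and (4) follows by induction because $\Lambda\ge1$.

*Step 1: reordering.* For two terms $\tau=w_1\cdots w_rF(g_a)$ and $\tau'=w_1'\cdots w_r'F(g_{a'})$,
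$$\langle\tau,\tau'\rangle=(-1)^r\langle w_r'\cdots w_1'w_1\cdots w_rF(g_a),F(g_{a'})\rangle.$$
Exchanging two adjacent brackets changes the right side by zero or by a similar expression with $2r-1$ brackets. Moving $r-1$ of those to the other side of the inner product bounds it by $N_rN_{r-1}$. Hence any permutation of the $2r$ brackets changes the value by at most $CN_rN_{r-1}$.

*Step 2: Wick's formula.* Call a term *simple* if each letter occurs in it at most twice, counting the occurrence in $F(g_a)$. For a simple term $\tau$, let $\bar\tau$ be its expectation with respect to those $g_b$ whose letter $b$ occurs twice.

Call a pair of terms $(\tau_1,\tau_2)$ *matched* if each letter that appears in the pair appears exactly twice in total. Both terms are then simple, and a letter that occurs twice in one is absent from the other. By independence,
$$\langle\tau_1,\tau_2\rangle=\langle\bar\tau_1,\bar\tau_2\rangle\qquad\text{for matched pairs.}\tag{6}$$

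A factor $w_j$ of a term is *isolated* if none of its letters occurs in another factor or in $F(g_a)$. For $0\le j\le r$, let $\mu_j$ be the maximum of $\|\bar\tau\|$ over the simple terms of order $r$ in which $w_1,\dots,w_j$ are isolated.

Let $\tau$ be any term of order $r$. Then $\|\tau\|^2$ is the expectation of a multilinear form with one Gaussian argument for each occurrence of a letter in the two copies of $\tau$. There are at most $2(rs+1)$ arguments. Wick's formula writes this expectation as a sum over the pairings of arguments that carry equal letters. The contribution of a pairing is obtained by giving each pair its own letter and taking the expectation. So each contribution is $\langle\tau_1,\tau_2\rangle$ for a matched pair of terms of order $r$. By (6),
$$N_r^2\le N_{r-1}^2+C\mu_0^2.\tag{7}$$

*Step 3: isolating one more factor.* Let $1\le j\le r$, and let $\tau=w_1\cdots w_rF(g_a)$ be simple with $w_1,\dots,w_{j-1}$ isolated. Form $\tau'=w_1'\cdots w_r'F(g_{a'})$ by replacing each letter that occurs twice in $\tau$ with its own new letter. Then $(\tau,\tau')$ is matched, and $\|\bar\tau\|^2=\langle\tau,\tau'\rangle$ by (6).

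Exchange $w_j$ and $w_j'$ to obtain
$$\tau_1=w_1\cdots w_{j-1}\,w_j'\,w_{j+1}\cdots w_rF(g_a),\qquad \tau_2=w_1'\cdots w_{j-1}'\,w_j\,w_{j+1}'\cdots w_r'F(g_{a'}).$$
This pair is still matched. Each letter of $w_j'$ is either new, or has its only occurrence in $\tau$ inside $w_j$. Thus $w_j'$ is isolated in $\tau_1$, and $w_1,\dots,w_{j-1}$ remain isolated. By symmetry the first $j$ factors of $\tau_2$ are isolated too. So $|\langle\tau_1,\tau_2\rangle|\le\mu_j^2$ by (6). Step 1 now gives
$$\mu_{j-1}^2\le\mu_j^2+CN_rN_{r-1}.\tag{8}$$

*Step 4: all factors isolated.* After renaming letters, a term with all factors isolated has the form $w_1^{(1)}\cdots w_r^{(r)}F(g_1)$ with $w_j\in W$. Using $\|\bar\tau\|\le\|\tau\|$, then Step 1, then independence, we get
$$\begin{aligned}
\mu_r^2&\le\sum_{w_1,\dots,w_r\in W}\|w_1^{(1)}\cdots w_r^{(r)}F(g_1)\|^2\\
&\le(-1)^r\sum_{w_1,\dots,w_r\in W}\big\langle(w_1^{(1)})^2\cdots(w_r^{(r)})^2F(g_1),F(g_1)\big\rangle+CN_rN_{r-1}\\
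&=\langle(\Lambda-1)^rF,F\rangle+CN_rN_{r-1}.
\end{aligned}$$
Together with (7), (8) and $N_{r-1}\le N_r$, this proves (5). ∎

### 4.3 Subellipticity

**Proposition 3.** *Let $\varepsilon=1/(2s)$. For $v\in\mathcal H^\infty$,*
$$\|\Lambda^\varepsilon v\|\le C\big(\|L^{1/2}v\|+\|v\|\big).$$

*Proof.* On $L^2(\Omega;\mathcal H)$ consider $A=1+T_s$ and $\tilde\Lambda=1-\sum_{w\in W}w^2$. Both are self-adjoint by (T3) applied to $\pi_s$.

The operator $\tilde\Lambda$ is a fixed polynomial of degree at most $2s$ in $Y_1,\dots,Y_s$. So (T2) for $\pi_s$ gives $\|\tilde\Lambda u\|\le C\|A^su\|$ on smooth vectors. Proposition 2 gives $\|\tilde\Lambda v\|\le C\|\Lambda v\|$ on $\mathcal H^\infty$. Applying (T5) to each inequality, we obtain
$$\|\tilde\Lambda^\varepsilon u\|\le C\|A^{1/2}u\|,\qquad\|\tilde\Lambda^{1-\varepsilon}v\|\le C\|\Lambda^{1-\varepsilon}v\|.$$
Put $v'=\Lambda^{2\varepsilon-1}v\in\mathcal H^\infty$. Since $v$ and $v'$ are not random,
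$$\|\Lambda^\varepsilon v\|^2=\langle\Lambda v,v'\rangle=\langle\tilde\Lambda v,v'\rangle\le\|\tilde\Lambda^\varepsilon v\|\,\|\tilde\Lambda^{1-\varepsilon}v'\|\le C\|A^{1/2}v\|\,\|\Lambda^\varepsilon v\|.$$
Finally, $\|A^{1/2}v\|^2=\|v\|^2+s\|L^{1/2}v\|^2$. ∎

### 4.4 The bootstrap

**Proposition 4.** *For integers $r\ge1$ and $v\in\operatorname{ran}\mathbf 1_{[0,1]}(L)$, we have $v\in\mathcal H^\infty$ and $\|\Lambda^rv\|\le C\|v\|$.*

*Proof.* First take any $v\in\mathcal H^\infty$, and put
$$u=\Lambda^rv,\qquad Y=Y_1,\qquad D=\prod_{j=1}^r\Big(1-\sum_{w\in W}(w^{(j)})^2\Big).$$
By independence, $\mathbb E(Y^2Dv)=-Lu$ and $\mathbb E(DY^2v)=-\Lambda^rLv$. The identity $Y^2D=DY^2+2Y[Y,D]-[Y,[Y,D]]$ therefore gives
$$\|L^{1/2}u\|^2=\langle\Lambda^rLv,u\rangle+2\langle[Y,D]v,Yu\rangle+\langle[Y,[Y,D]]v,u\rangle.$$
By the Leibniz rule, $[Y,D]$ and $[Y,[Y,D]]$ are fixed linear combinations of products of at most $2r$ brackets. By Proposition 2, both send $v$ to a vector of norm at most $C\|u\|$. Also $\|Yu\|=\|L^{1/2}u\|$. Hence
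$$\|L^{1/2}u\|\le C\big(\|\Lambda^rLv\|+\|u\|\big).$$
Proposition 3, applied to $u$, yields
$$\|\Lambda^{r+\varepsilon}v\|\le C_0\big(\|\Lambda^rLv\|+\|\Lambda^rv\|\big),\qquad C_0=C_0(r,s).\tag{9}$$

Let $\mathcal B$ be the unit ball of $\operatorname{ran}\mathbf 1_{[0,1]}(L)$. Each $v\in\mathcal B$ equals $e^{-L}v_0$ for some $v_0$ with $\|v_0\|\le e$. So (T1) shows that $\mathcal B\subset\mathcal H^\infty$ and that $\beta=\sup_{v\in\mathcal B}\|\Lambda^rv\|$ is finite.

Since $L\mathcal B\subset\mathcal B$, (9) gives $\|\Lambda^{r+\varepsilon}v\|\le2C_0\beta$ on $\mathcal B$. Hölder's inequality for the spectral measure of $\Lambda$ then gives $\beta\le(2C_0\beta)^{r/(r+\varepsilon)}$. Thus $\beta\le(2C_0)^{r/\varepsilon}$. ∎

Combine Propositions 2 and 4, and apply them to the generators $\lambda^{-1/2}X_i$. This is allowed because the constants do not depend on the representation. For arbitrary letters we obtain the Bernstein inequality
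$$\|Y_{a_1}\cdots Y_{a_{2r}}F(g_a)\|\le C(r,s)\lambda^r\|F\|\quad\text{if all }F_i\in\operatorname{ran}\mathbf 1_{[0,\lambda]}(L).\tag{10}$$

## 5. Proof of Theorem A

Constants now depend only on $p,k,s$. Fix a letter $a$ and put $JF=F(g_a)$. By (T6), $J$ maps $L^q(M;\mathbb C^n)$ to $L^q(\Omega\times M)$ with a bound depending only on $q$. By (10), Lemma 1 applies with $S=L$ and $T=T_k$.

For $F\in\mathcal D^n$, use (T2) for $\pi_k$ and then Lemma 1:
$$\|Y_1\cdots Y_kF(g_a)\|_p\le C\|(1+T_k)^{k/2}JF\|_p\le C\|(1+L)^{k/2}F\|_p.$$
Replacing $X_i$ by $\eta^{-1/2}X_i$ gives
$$\|Y_1\cdots Y_kF(g_a)\|_{L^p(\Omega\times M)}\le C\|(\eta+L)^{k/2}F\|_{L^p(M;\mathbb C^n)}\tag{11}$$
for every $\eta>0$. By (T1) this also holds for $\eta=0$.

**Upper bound.** Take $a=k+1$ and $F=(f,0,\dots,0)$. Then
$$Y_1\cdots Y_kF(g_a)=g_{k+1,1}\sum_{i_1,\dots,i_k}g_{1,i_1}\cdots g_{k,i_k}X_{i_1}\cdots X_{i_k}f.$$
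At each point of $M$ this is a Gaussian polynomial of degree $k+1$ with $L^2(\Omega)$ norm $|\nabla^kf|$. By (T6) and (11),
$$\|\nabla^kf\|_p\le C\|(\eta+L)^{k/2}f\|_p\qquad(\eta\ge0).\tag{12}$$

**Lower bound.** Put $\operatorname{div}F=\sum_iX_iF_i$, and take $a=k$ in (11). The expectation of $Y_1\cdots Y_kF(g_k)$ with respect to $g_k$ is $Y_1\cdots Y_{k-1}\operatorname{div}F$. Jensen's inequality and (T6) give
$$\|\nabla^{k-1}\operatorname{div}F\|_p\le C\|L^{k/2}F\|_p\qquad(k\ge1).\tag{13}$$

We prove $\|L^{k/2}f\|_p\le C\|\nabla^kf\|_p$ by induction. The case $k=0$ is trivial. For $k=1$ and $h\in\mathcal D$, (12) with the conjugate exponent $p'$ gives
$$|\langle L(\eta+L)^{-1/2}f,h\rangle|=|\langle\nabla f,\nabla(\eta+L)^{-1/2}h\rangle|\le C\|\nabla f\|_p\|h\|_{p'}.$$
Let $\eta\to0$ and take the supremum over $h$.

Now let $k\ge1$, and assume the bound for the orders $k-1$ and $k$. Since $L=-\operatorname{div}\nabla$,
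$$\|L^{(k+1)/2}f\|_p\le C\|\nabla^{k-1}\operatorname{div}\nabla f\|_p\le C\|L^{k/2}\nabla f\|_p\le C\|\nabla^{k+1}f\|_p.$$
The first inequality is the case $k-1$ applied to $Lf$. The second is (13). For the third, apply the case $k$ to $\sum_ig_{1,i}X_if$, raise to the power $p$, take expectations and use (T6). This proves Theorem A. ∎

## 6. Necessity of the step, and the endpoint

**Proposition 5.** *Let $k\ge2$ and $1<p<\infty$. For large $s$, the best constant in the upper bound of (1) is at least $s/C(p,k)$.*

*Proof.* On $\mathbb R$ take $X_1=d/dx$ and $X_2=iV$, where $V$ is the Chebyshev polynomial of degree $d=s-1$. These generate an isometric representation of a group of step $s$, acting by translations and unimodular multipliers.

Fix a nonzero $f\in C_c^\infty(-\frac12,\frac12)$. On its support $V(x)=\cos(d\arccos x)$, so $|V^{(j)}|\le C_jd^j$. Up to an error $O(d^{k-2})$, the function $(Vf)^{(k-1)}$ equals $\pm d^{k-1}(1-x^2)^{-(k-1)/2}f$ times the sine or cosine of $d\arccos x$. Hence $\|X_1^{k-1}X_2f\|_p\ge d^{k-1}/C$ for large $d$.

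On the other hand $L=-d^2/dx^2+V^2$, so $\|L^jf\|_p\le C_jd^{2j-2}$ for integers $j\ge1$. Thus $\|L^{k/2}f\|_p\le Cd^{k-2}$ for even $k$. For odd $k\ge3$ the same bound follows from the moment inequality $\|L^{1/2}u\|_p^2\le C\|u\|_p\|Lu\|_p$, which holds with an absolute constant for contraction semigroups. ∎

**Proof of Corollary B.** By Theorem A, $\mathcal R=\nabla^2L^{-1}$ has $L^2$ norm at most $C_1=C(2,2,s)$. It suffices to treat $0\le f\in L^1\cap L^2$, and we follow the argument of [OSS].

Given $\lambda>0$, [MWZ, Theorem 1.2 with $\alpha=2$] provides a decomposition $f=b+Lu$ such that:

- $0\le b\le\lambda$ and $\|b\|_1=\|f\|_1$;
- $0\le u\in D(L)$;
- $\nabla u=0$ almost everywhere outside a set $E$ with $|E|\le\|f\|_1/\lambda$.

Each $X_ju$ has horizontal gradient in $L^2$, and this gradient vanishes almost everywhere on $\{X_ju=0\}$ [MWZ, Lemma 2.6]. So $\mathcal Rf=\mathcal Rb$ almost everywhere outside $E$. Therefore
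$$|\{|\mathcal Rf|>\lambda\}|\le|E|+C_1^2\lambda^{-2}\|b\|_2^2\le(1+C_1^2)\|f\|_1/\lambda.\qquad∎$$

## 7. Rough coefficients: proof of Theorem C

We again verify the Bernstein hypothesis of Lemma 1. The proof combines a dimension-free uncertainty inequality of Fefferman–Phong type with a weighted estimate in the style of Agmon.

**Lemma 6.** *Let $V$ satisfy (2), and let $S=-\Delta+V$ on $\mathbb R^n$. For integers $r\ge1$, $\lambda>0$ and $v\in\operatorname{ran}\mathbf 1_{[0,\lambda]}(S)$,*
$$\|V^rv\|\le C(r,d,\delta,\kappa)\lambda^r\|v\|.$$

*Proof.* The class of functions satisfying (2), for some $Q$ of degree at most $d$, is invariant under dilations and under multiplication by positive constants. So assume $\lambda=1$. Write $\mathcal E(u)=\int(|\nabla u|^2+V|u|^2)$.

*A slowly varying weight.* Let $g$ be a standard Gaussian vector in $\mathbb R^n$, and put
$$q(x,t)=\mathbb E|Q(x+tg)|^2,\qquad\rho(x)=1+\sum_{j=1}^{2d+1}q(x,j).$$
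The function $q(x,\cdot)$ is a nonnegative polynomial of degree at most $2d$. Lagrange interpolation gives, for $0<h\le1$,
$$|Q(x)|^2\le C\rho(x),\qquad\rho(x)-1\le Ch^{-2d}\max_{1\le j\le2d+1}q(x,jh).\tag{14}$$
For a unit vector $e$, Gaussian integration by parts gives
$$e\cdot\nabla_xq(x,t)=t^{-1}\mathbb E\big[(e\cdot g)|Q(x+tg)|^2\big].$$
By Cauchy–Schwarz and (T6), the modulus of this is at most $Cq(x,t)/t$. Hence $|\nabla\rho|\le C\rho$.

*The uncertainty inequality.* For $t>0$ put $\psi_t=\min(t^{-2},V)$. For $u$ in the form domain,
$$\psi_t(x+tg)|u(x)|^2\le2t^{-2}|u(x+tg)-u(x)|^2+2(V|u|^2)(x+tg).$$
Integrate in $x$ and take expectations. Since $\mathbb E\|u(\cdot+tg)-u\|^2\le t^2\|\nabla u\|^2$, we get
$$\int\mathbb E[\psi_t(x+tg)]\,|u(x)|^2dx\le2\mathcal E(u).$$
By (T6) and the Paley–Zygmund inequality, $|Q(x+tg)|^2\ge q(x,t)/2$ with probability at least $1/C$. Consequently
$$\int\min\big(t^{-2},q(x,t)^{\delta/2}\big)|u(x)|^2dx\le C\mathcal E(u).\tag{15}$$
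Let $R\ge2$ and $h=R^{-1/(4d)}$. If $\rho(x)\ge R$, then (14) gives $q(x,jh)\ge R^{1/2}/C$ for some $1\le j\le2d+1$. Summing (15) over these values $t=jh$ yields
$$\int_{\{\rho\ge R\}}|u|^2\le CR^{-\sigma}\mathcal E(u),\qquad\sigma=\min\Big(\frac1{2d},\frac\delta4\Big).\tag{16}$$

*The weighted estimate.* For $\ell\ge1$ put $\varphi=\min(\rho,\ell)^{r\delta/2}$. This function is bounded, and $|\nabla\varphi|\le C\varphi$ uniformly in $\ell$. Let $\mathcal B$ be the unit ball of $\operatorname{ran}\mathbf 1_{[0,1]}(S)$, and let $\beta=\sup_{v\in\mathcal B}\|\varphi v\|<\infty$. Since $S\mathcal B\subset\mathcal B$, each $v\in\mathcal B$ satisfies
$$\mathcal E(\varphi v)=\operatorname{Re}\langle\varphi Sv,\varphi v\rangle+\|v\nabla\varphi\|^2\le C\beta^2.$$
Split $\|\varphi v\|^2$ over $\{\rho<R\}$ and $\{\rho\ge R\}$, and use (16). This gives
$$\beta^2\le R^{r\delta}+CR^{-\sigma}\beta^2.$$
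Choosing $R$ with $CR^{-\sigma}\le\frac12$ shows that $\beta\le C$. Now let $\ell\to\infty$, and note that $V^r\le C\rho^{r\delta/2}$ by (2) and (14). ∎

**Proof of Theorem C.** Write $H_0=-\Delta_x$ and $K=-c(x)\Delta_y$, so that $H$ is their form sum. The operator $e^{-tK}$ is the heat flow in $y$ for time $tc(x)$. Thus $H_0$ and $K$ are contraction generators. By the Trotter–Kato product formula, so is $H$.

After a Fourier transform in $y$, the operator $K$ is multiplication by $|\xi|^2c(x)$, and $H$ is the direct integral of the operators $-\Delta_x+|\xi|^2c(x)$. Lemma 6 applies to each of these with the same constant. By Plancherel's theorem, (3) holds with $S=H$, $T=K$ and $J=I$. Writing $B=\eta+H$, Lemma 1 gives
$$\|(\eta+K)^\alpha B^{-\alpha}\|_{p\to p}\le C\qquad(\alpha=\tfrac12,1;\ \eta>0).\tag{17}$$

The case $p=2$, $\alpha=1$ shows that $D(H)\subset D(K)$. Testing against $C_c^\infty$ then shows that $D(H)\subset D(H_0)$, with $H_0=H-K$ on $D(H)$. Hence
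$$(\eta+H_0)B^{-1}=I-(\eta+K)B^{-1}+\eta B^{-1}$$
is bounded on $L^2$ and on $L^p$, uniformly in $\eta$. Interpolate the family $(\eta+H_0)^zB^{-z}$, $0\le\operatorname{Re}z\le1$, as in Lemma 1, now with the exponent $p$ on both boundary lines. By (T4),
$$\|(\eta+H_0)^{1/2}B^{-1/2}\|_{p\to p}\le C.\tag{18}$$

The Euclidean case of (12), which is Stein's theorem, states that $\nabla(\eta-\Delta)^{-1/2}$ has $L^p$ norm at most $C_p$, for every $\eta>0$ and in every dimension. Apply it in $x$ for fixed $y$. Apply it also in $y$ for each fixed $x$ with $c(x)>0$, using $\eta/c(x)$ in place of $\eta$. Together with (17) and (18), this gives
$$\|\nabla_xB^{-1/2}f\|_p+\|c^{1/2}\nabla_yB^{-1/2}f\|_p\le C\|f\|_p.$$
The operator $H$ is injective, and $(\nabla_x,c^{1/2}\nabla_y)H^{-1/2}$ is an isometry on $L^2$. So as $\eta\to0$ the functions on the left converge in $L^2$ to the Riesz transforms of $f$. Fatou's lemma finishes the proof for $H$.

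For $-\Delta+c$ the proof is the same, with $K$ equal to multiplication by $c$. No Fourier transform is needed, and the inequality $c^{1/2}\le(\eta+c)^{1/2}$ replaces Stein's theorem in $y$. ∎

We have not determined the optimal growth of $C(p,k,s)$ in $p$ or $s$, nor whether Corollary B holds for orders $k\ge3$.
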